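\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{\bf On Approximating Undirected Longest Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The LONGEST PATH problem asks for a simple path of maximum length in a graph on $n$ vertices. For undirected graphs, the best published polynomial time approximation ratio is $n/\exp(\Omega(\sqrt{\log n}))$. Karger, Motwani and Ramkumar conjectured that for some $\delta>0$ it is NP-hard to achieve the ratio $n^{\delta}$.

We give, for every $\eps>0$, a deterministic polynomial time algorithm with ratio
$$n^{\eps}.$$
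So the conjecture is false unless P=NP. The same ratio holds for cycles, for paths with prescribed ends, and for nonnegative edge weights. In particular, a cycle of length $n^{1-\eps}$ can be found in polynomial time in every Hamiltonian graph. The ratio cannot be improved to $2^{\log^{1-\gamma}n}$, for any $\gamma>0$, unless NP has quasi-polynomial time algorithms.
\end{abstract}

\section{Introduction}

Let $G$ be a graph on $n$ vertices and let $L$ be the length of its longest simple path. Computing $L$ is NP-hard, so one asks how long a path can be found in polynomial time. For directed graphs the answer is largely negative: Bj\"orklund, Husfeldt and Khanna \cite{BHK04} ruled out the approximation ratio $n^{1-\eps}$ unless P=NP.

For undirected graphs the known bounds are far apart. The algorithms of Monien \cite{M85} and of Alon, Yuster and Zwick \cite{AYZ95} find paths of about logarithmic length. Bj\"orklund and Husfeldt \cite{BH03} were the first to go beyond this, and Gabow \cite{G07} reached superpolylogarithmic length. The best bound, $\exp(\Omega(\sqrt{\log L}))$, is due to Gabow and Nie \cite{GN08}. Feder and Motwani \cite{FM10}, following \cite{FMS02}, obtained length $L^{\Omega(1/\log d)}$ in graphs of maximum degree $d$, and $n^{\Omega(1/\log\log n)}$ in Hamiltonian graphs. See \cite{FGSS23} for more history. In the other direction, Karger, Motwani and Ramkumar \cite{KMR97} proved that the ratio $2^{\log^{1-\gamma}n}$ is not achievable for any $\gamma>0$, unless NP has quasi-polynomial time algorithms. They conjectured that the ratio $n^\delta$ is NP-hard to achieve for some $\delta>0$.

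\subsection{Our results}

Our main result is

\begin{theorem}\label{thm:main}
Fix any $\eps>0$. There is a deterministic polynomial time algorithm that, given an undirected graph with nonnegative integer edge weights, $t\ge1$ of them positive, finds a simple path of weight at least
$$\OPT/t^{\eps},$$
where $\OPT$ is the maximum weight of a simple path. The same holds for simple cycles, and for simple paths between two given vertices.
\end{theorem}

As $t\le n^2$ in a simple graph, we get

\begin{corollary}\label{cor:main}
For every $\eps>0$, LONGEST PATH and LONGEST CYCLE in undirected graphs can be approximated within $n^\eps$ in polynomial time.
\end{corollary}

Thus, assuming P$\neq$NP, the conjecture of \cite{KMR97} fails. Measured by the exponent of $n$ in the ratio, the threshold is $0$ for undirected graphs and $1$ for directed graphs.

The degree of our polynomial grows very quickly with $1/\eps$, and the algorithm is not practical. Also, Corollary \ref{cor:main} gives length $L^{1-\eps}$ only when $L\ge n^{\Omega(1)}$. We leave open whether this length can be reached for smaller $L$.

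\subsection{Finding a long $r$-simple path}

Abasi, Bshouty, Gabizon and Haramaty \cite{ABGH14} call a walk \emph{$r$-simple} if it visits no vertex more than $r$ times. They observe that such walks correspond to simple paths in the graph obtained by replacing each vertex with $r$ copies. Hence for all $r\le n$ the longest $r$-simple path in an undirected graph can be approximated within $n^\eps$ in polynomial time, without any increase in the number of visits.

\section{Overview of the proof of Theorem \ref{thm:main}}

Call the edges of positive weight \emph{terminals}. The algorithm is recursive. It may lose a factor of about $\kappa^{\eps/2}$, and make $\poly(\kappa)$ calls, whenever it divides the number of terminals by $\kappa$.

\paragraph{Gluing many paths}
Suppose that a set $Z$ of about $\kappa$ vertices, which we call \emph{marks}, cuts the graph into pieces with $t/\kappa$ terminals each. By recursion we find heavy paths between marks inside the pieces (Section \ref{sec:find}). We then try to glue them (Section \ref{sec:glue}). We first turn them into disjoint cycles, each connected to many marks. If these cycles are joined by many disjoint paths, then either pairs of them can be merged with almost no loss, or large groups can be merged with a loss that is small compared to the group size. Repeating this gives one cycle, at a total loss of a small power of $\kappa$.

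\paragraph{When gluing fails}
Every failure exhibits a set $Y$ of vertices that cuts off more than $|Y|$ marks. We call this a \emph{defect}. It lets us either shrink $Z$, or move some terminals to a coarser scale $\kappa'<\kappa$. Each scale is therefore finished after $\poly(\kappa)$ failures.

\paragraph{The coarsest scales}
For bounded $\kappa$ we guess how an optimal cycle passes between the pieces. Solving a piece then means finding a cycle through several prescribed edges. To keep their number bounded, we show that among many pieces there is one for which two prescribed edges suffice (Section \ref{sec:regions}). Section \ref{sec:alg} puts the parts together.

\medskip
Several ingredients come from earlier work. Lemma \ref{lem:vines} is a variant of a theorem of Bondy and Locke \cite{BL81} and uses their pair of disjoint vines. Lemma \ref{lem:EP} is the argument of Erd\H{o}s and P\'osa \cite{EP65}. Growing a subgraph of low degree until its saturated vertices form a separator goes back to F\"urer and Raghavachari \cite{FR94}, and degree reduction was applied to long cycles in \cite{FM10}. The set $Z_0$ in Section \ref{sec:alg} is a simple form of the decomposition into unbreakable parts \cite{KT11}. Lemma \ref{lem:thin} is in the spirit of Arora's patching lemma \cite{A98}.

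\section{Definitions and Preliminary Results}\label{sec:prelim}

Graphs are undirected and may have parallel edges. From now on paths and cycles are simple, and \emph{disjoint} subgraphs are vertex-disjoint. For a subgraph $F$, an \emph{$F$-ear} is a path with at least one edge that has its two ends, and no other vertex or edge, in $F$. For a vertex set $Z$, a \emph{$Z$-bridge} is a single edge with both ends in $Z$, or the set of all edges with an end in one component of $G-Z$. A \emph{block} is a maximal connected subgraph without a cut vertex. ``We can find'' always means in deterministic polynomial time.

\begin{dfn}
An \emph{instance} $(G,S,w)$ consists of a graph $G$, a nonempty set $S$ of \emph{special} edges, and nonnegative integer edge weights $w$ that vanish on $S$. A \emph{terminal} is an edge of positive weight. A \emph{solution} is a cycle that contains $S$.
\end{dfn}

Besides the theorems of Menger, Ramsey and Erd\H{o}s--Szekeres, we use two known results.

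\begin{theorem}[Robertson and Seymour \cite{RS95}]\label{thm:RS}
For fixed $k$, we can find disjoint paths joining $k$ given pairs of vertices whenever they exist. In particular, we can find a cycle through $k$ given vertices and edges whenever one exists.
\end{theorem}

\begin{theorem}[Mader \cite{M78}; see \cite{CCG08} for an algorithm]\label{thm:mader}
Given disjoint vertex sets $A_1,\ldots,A_m$ and an integer $k\geq 1$, we can find either $k$ disjoint paths, each joining two different sets $A_i$, or a set of at most $2k-2$ vertices that meets all such paths.
\end{theorem}

\begin{lemma}\label{lem:vines}
Let $R$ be a path with at least one inner vertex, whose ends $x,y$ are joined by three internally disjoint paths. We can find four cycles that cover the edges of $R$.
\end{lemma}
\begin{proof}
Orient all paths from $x$ to $y$. Consider the $R$-ears that the three paths traverse in the forward direction of $R$. No two of them start at the same vertex other than $x$, or end at the same vertex other than $y$. Each inner vertex of $R$ is avoided by two of the paths, so two of these ears jump over it.

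We choose disjoint families $V_1,V_2$ of these ears, each jumping over all inner vertices. To do so, always extend the family that is behind, by an unused ear over its first uncovered vertex. Only the last ear of the other family can jump over this vertex, so such an ear exists. Then make both families inclusion-minimal. Now each edge of $R$ is spanned by one or two ears of $V_i$, and $V_i$ together with the edges spanned once is a cycle.

The graph $R\cup V_1\cup V_2$ again has three internally disjoint $x$--$y$ paths. Indeed, subdivide the ears and delete two vertices other than $x,y$. If at most one of them is on $R$, an ear over it survives. Otherwise they are $u$ and $v$, in this order on $R$. Some ear over $u$ does not end at $v$, and some ear over $v$ does not start at $u$, so $x$ and $y$ stay connected.

We repeat the construction with the new three paths as long as the number of their ears decreases. At the end their ears are exactly $V_1\cup V_2$. An edge $e$ of $R$ splits $V(R)$ in two, and each of the three paths crosses between the two parts an odd number of times. So if $e$ is on none of them, it is spanned by an odd number of ears, and lies on the cycle of $V_1$ or of $V_2$. Two more cycles cover the three paths.
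\end{proof}

\begin{lemma}\label{lem:ladder}
Suppose two disjoint cycles are joined by $k^2+1$ disjoint paths with no inner vertex on the cycles. We can find $k$ ways to merge them into one cycle, using two of the paths, so that each vertex and edge of the two cycles is lost in at most one of the ways.
\end{lemma}
\begin{proof}
By Erd\H{o}s--Szekeres, $k+1$ of the paths appear in the same order on both cycles, for suitable orientations. Add two consecutive ones and delete the two arcs between them.
\end{proof}

\begin{lemma}\label{lem:EP}
In a graph of bounded degree with $O(m)$ vertices of degree at least three and with cycle space of dimension $r$, we can find $\Omega(r/\log m)$ disjoint cycles.
\end{lemma}
\begin{proof}
Delete vertices of degree at most one as long as possible. Breadth-first search, with the vertices of degree two suppressed, gives a cycle with $O(\log m)$ vertices of degree at least three. Deleting it lowers the dimension by $O(\log m)$. Repeat.
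\end{proof}

\section{From Many Paths to One Cycle}\label{sec:glue}

Fix $0<\eps\le1$ and put $\alpha=\eps/10$, $\delta=1/1000$ and $\Delta=10^{10}$. The constant $\Lambda$ is chosen in Lemma \ref{lem:merge} and depends only on $\eps$.

In this section $(G,S,w)$ is an instance with $|S|\le q$, where $q$ is a constant. We are given an induced subgraph $\Gamma$ that contains no end of a special edge, and a set $Z\subseteq V(\Gamma)$ of \emph{marks}. The constant $H$ is sufficiently large in terms of $\eps$ and $q$ only, and $K$ is an arbitrary further constant. Some vertex sets are called \emph{large} and the others \emph{small}. We assume:
\begin{itemize}
\item[(U)] For every vertex set $Y$, at most $K$ components of $\Gamma-Y$ are large. If $|Y|\le H$, at most one is.
\end{itemize}
Hidden constants, and the phrase ``$m$ is sufficiently large'', may depend on $\eps,q,H$ and $K$.

\begin{dfn}
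A \emph{defect} is a pair $(Y,M)$ with $Y\subseteq V(\Gamma)$, $\emptyset\ne M\subseteq Z$ and $|M|\ge\frac32|Y|$, such that large components of $\Gamma-Y$ avoid $M$, and small ones contain at most $H$ vertices of $M$ each.

An \emph{anchor set} is a set of vertices, each given with a possibly trivial path in $\Gamma$ (its \emph{tail}) to a mark, such that these marks are distinct and no vertex lies on more than ten tails.
\end{dfn}

\begin{lemma}\label{lem:link}
\begin{enumerate}
\item[(a)] Let $A$ be an anchor set with $|A|\ge\max(20|Y|,4KH)$. If every component of $\Gamma-Y$ contains at most $H$ anchors, we can find a defect.
\item[(b)] Let an anchor set $A$ with $|A|\ge4KH$ be partitioned into parts of size at most $H$. We can find a defect, or $|A|/40$ disjoint paths in $\Gamma$, each joining two different parts.
\item[(c)] Given two anchor sets of size $a\le H$, we can find a defect, or $a/20$ disjoint paths between them in $\Gamma$.
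\end{enumerate}
\end{lemma}
\begin{proof}
(a) At least $|A|/2$ tails avoid $Y$, and at most $KH\le|A|/4$ of these lie in large components. Let $M$ consist of the marks of the others.

(b) Apply Theorem \ref{thm:mader} and then (a).

(c) Otherwise a set $Y$ with $|Y|<a/20$ separates the two sets. Each of them has $a/2$ tails that avoid $Y$. By (U), for one of the two sets all these tails lie in small components. Let $M$ consist of their marks.
\end{proof}

\emph{Every procedure in the rest of this section is allowed to stop and return a defect instead of its stated output.}

\subsection{Closing the paths}

\begin{dfn}
An \emph{$m$-system} consists of paths $R_1,\ldots,R_m$ in $\Gamma$, and for each end of each path a connected subgraph of $\Gamma$ containing it, called its \emph{support}, such that:
\begin{itemize}
\item no support contains an edge or an inner vertex of any $R_i$;
\item the $m$ graphs formed by a path and its two supports are disjoint;
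\item a given anchor set contains at least $1000$ vertices of every support.
\end{itemize}
The system is \emph{marked} if these anchors, and the ends of all the paths, are marks.
\end{dfn}

A \emph{measure} for the system is a nonnegative function $\mu$ on edges that sums to $1$ on each $R_i$ and vanishes elsewhere. We often use the following observation. A subgraph of measure at least $x$ meets at least $x$ of the paths. In a marked system, vertices taken from distinct paths form an anchor set with disjoint tails.

\begin{lemma}\label{lem:close}
Given an $m$-system with a measure, for sufficiently large $m$, we can find $\Omega(m/\log m)$ disjoint cycles in $\Gamma$, each of measure at least $\delta$.
\end{lemma}
\begin{proof}
Subdivide edges so that each has measure less than $\delta$, and regard $\mu$ as a length. Start with $F=\bigcup R_i$, and let $Y_1$ always denote the set of vertices of degree $\Delta$ in $F$. While some $F$-ear in $\Gamma-Y_1$ has its ends at distance at least $\delta$ in $F$ (possibly infinite), add it to $F$. Stop after at most $2m$ ears. Every cycle of $F$ has measure at least $\delta$, as one sees from its last added ear. If the cycle space of $F$ has dimension at least $m/100$, Lemma \ref{lem:EP} finishes the proof.

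Otherwise fewer than $2m$ ears were added, no further ear qualifies, and $|Y_1|\le4m/(\Delta-2)$. At least $m/2$ of the paths $R_i$ contain at most eight ends of ears. Each of these has a subpath $I_i$ of measure at least $1/10$ whose vertices are inner vertices of $R_i$ of degree two in $F$. Split $I_i$ into three consecutive disjoint subpaths $I_i^-,I_i^0,I_i^+$ of measure at least $1/40$. Let $G_i$ consist of $I_i$ and of the $V(F)$-bridges outside $F$ that touch $I_i^0$, with $Y_1$ deleted. Since no ear qualifies, $G_i$ meets $F$ only in $I_i$. So the graphs $G_i$ are disjoint.

Contract $I_i^-$ and $I_i^+$ in $G_i$. If three internally disjoint paths join the two resulting vertices, Lemma \ref{lem:vines} gives a cycle of measure at least $1/160$, which lifts to $G_i$. If this happens for $m/4$ indices, we are done.

So assume that for at least $m/4$ indices, at most two vertices outside $I_i^-\cup I_i^+$ separate $I_i^-$ from $I_i^+$ in $G_i$. Let $Y$ be the union of $Y_1$ and these separators, so that $|Y|\le 3m$. Let $F'$ be $F$ with the corresponding paths $I_i^0$ deleted. No path in $\Gamma-Y$ joins two components of $F'$. To see this, split such a path at its vertices in $F'$. Each part either lies in some $G_i$ and has both ends on the same side of $I_i^0$, or has its ends at distance less than $\delta$ in $F$.

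As the cycle space of $F$ has dimension less than $m/100$, at least $m/5$ components of $F'$ are adjacent to a deleted path. Each contains an end of some $R_i$, and we choose the support of one such end. At least $m/6$ of the chosen supports avoid $Y_1$. They cannot enter any $G_i$, so they lie in distinct components of $\Gamma-Y$. Replace each subdivision vertex in $Y$ by the two ends of its edge, so that $|Y|\le6m$. Lemma \ref{lem:link}(a), with $1000$ anchors from each of these supports, gives a defect.
\end{proof}

\subsection{Anchoring the cycles}

A family of disjoint cycles in $\Gamma$ is \emph{anchored} if a given anchor set contains $\Lambda$ vertices of each cycle.

\begin{lemma}\label{lem:anchor}
Given a marked $m$-system with a measure, for sufficiently large $m$, we can find an anchored family of at most $m$ cycles with total measure $\Omega(m/\log m)$.
\end{lemma}
\begin{proof}
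Apply Lemma \ref{lem:close}, and take a maximal matching between the cycles and the paths with which they share an edge. The unmatched cycles have all their measure on matched paths, so a constant fraction of the cycles is matched. After renumbering, we have disjoint cycles $C_1,\ldots,C_p$ of measure at least $\delta$, where $p=\Omega(m/\log m)$ and $C_i$ shares an edge with $R_i$.

\emph{Step 1: joining the cycles into blocks.}
Start with $F=\bigcup C_i$, and let $Y_1$ always denote the set of vertices of degree at least $\Delta$ in $F$. While some cycle of $\Gamma-Y_1$ contains edges from two blocks of $F$, add to $F$ a minimal set of $F$-ears of this cycle that merges some two blocks.

The $k$ ears added in one round lie on a cycle through edges $e,f$ from different old blocks. So the number of blocks decreases. The $k$ stretches of this cycle between the ears lie in different components of $F$. Otherwise a path of $F$ would split the cycle into two cycles with fewer ears, and one of them would contain an edge of that path together with $e$ or $f$ from another block. So the number of components decreases by $k-1$. It follows that at most $2p$ ears are ever added. At the end $F$ has degree at most $\Delta+1$, and $|Y_1|\le4p/(\Delta-2)$.

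Call $C_i$ \emph{plain} if at most $16$ of its vertices have degree more than two in $F$. At least $3p/4$ cycles are plain. Put $\beta=(\Delta+1)^{\Lambda+2}$; we may assume $H\ge\beta$.

\emph{Step 2: small blocks give a defect.}
Suppose $p/2$ plain cycles lie in blocks of $F$ that contain fewer than $\beta$ plain cycles. Keep those for which $C_i$, $R_i$ and the supports of $R_i$ avoid $Y_1$. At least $p/3$ are kept, and each block of $\Gamma-Y_1$ contains fewer than $\beta$ of them. Give each kept cycle an anchor in $C_i\cap R_i$. Root the forest of blocks and cut vertices of $\Gamma-Y_1$. Starting from $Y=Y_1$, we \emph{cut above} a block by adding its parent cut vertex, if there is one, to $Y$.

If half of the kept cycles lie in blocks with at least $100$ kept cycles, cut above these blocks and apply Lemma \ref{lem:link}(a) to their anchors. Otherwise choose $p'\ge p/600$ kept cycles in distinct blocks. Let $\ell$ be the number of chosen blocks with no chosen descendant. The chosen blocks are covered by $\ell$ disjoint descending paths of the forest.

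If $\ell\le p'/100$, cut above the first chosen block on each path and above every hundredth one after it. Then $|Y|\le p'/20$, every component of $\Gamma-Y$ has at most $100$ of the $p'$ anchors, and Lemma \ref{lem:link}(a) applies.

If $\ell>p'/100$, cut above the $\ell$ lowest chosen blocks. Then $|Y|\le1.1\ell$. Consider such a block, with cycle $C_i$ and parent $x$, and let $B$ be the component of $\Gamma-Y$ containing $C_i-x$. Its neighbors lie in $Y_1\cup\{x\}$. If $x$ is not an inner vertex of $R_i$, both ends of $R_i$ lie in $B\cup\{x\}$. Otherwise one end lies in $B$, and so does its whole support. In both cases we get two marks in $B\cup\{x\}$ that belong to $R_i$ or its supports. The components $B$ are distinct. After discarding the large ones, we have $2\ell-2K\ge\frac32|Y|$ marks, which is a defect.

\emph{Step 3: large blocks give the family.}
We may now assume that $p/4$ plain cycles lie in blocks of $F$ with at least $\beta$ plain cycles. Each of them contains a path $e_i$ of measure at least $\delta/16$ whose inner vertices have degree two in $F$. Regard $e_i$ as an edge. In each of these blocks start with a cycle through one $e_i$, and repeatedly add an ear through an $e_i$ that is still missing. Let $F'$ be the union of the resulting $2$-connected graphs. Its \emph{nodes} are the ends of these ears and the ends of the edges $e_i$.

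The nodes form an anchor set. Each node is an end of some $e_i$, or of the ear added for $e_i$. Its tail follows this ear to $e_i$, and then goes through $C_i$, $R_i$ and a support of $R_i$ to a mark. Each index $i$ is used by at most four tails. A vertex starts at most one tail, is inside the ear part of at most one, and is on the later parts of at most eight.

Suppress all vertices of $F'$ other than nodes. By the choice of $\beta$, the block of $e_i$ has a node at distance at least $\Lambda$ from $e_i$. So $e_i$ lies on a cycle $C_i'$ with more than $\Lambda$ nodes. Let $\pi_i$ be a subpath of $C_i'$ with $\Lambda$ nodes that contains $e_i$. A uniformly random element $E$ of the binary cycle space of $F'$ agrees with $C_i'$ on all edges at the nodes of $\pi_i$ with probability at least $2^{-\Lambda(\Delta+1)}$, since these are consistent affine conditions. By the method of conditional expectations we find $E$ for which this holds for a set $I$ of $\Omega(p)$ indices.

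Give $E$ an Eulerian orientation. Sending $1/\Delta$ along each edge is a circulation that respects unit vertex capacities. By integrality of circulations, we find disjoint directed cycles that contain at least $|I|/\Delta$ of the edges $e_i$ with $i\in I$. All vertices of $\pi_i$ have degree two in $E$, so a cycle through $e_i$ contains $\pi_i$. The cycles that contain such an edge are the required family.
\end{proof}

\subsection{Merging the cycles}

\begin{lemma}\label{lem:merge}
If $\Lambda$ is sufficiently large in terms of $\alpha$, then from an anchored family of $m$ cycles with total measure $W$ we can find one cycle in $\Gamma$ of measure $\Omega(W/m^\alpha)$.
\end{lemma}
\begin{proof}
Choose constants $g_1\ll g_2\ll g_3\ll\Lambda$ with $g_1$ large, $g_1^\alpha\ge2$, $g_2^\alpha\ge g_1^3$ and $g_3^\alpha\ge g_2^2$. For $m\ge4KHg_1$, we find an anchored family with at most $m/g$ cycles and measure at least $W/g^\alpha$, for some $g\in\{g_1,g_2,g_3\}$. This does not decrease $W/m^\alpha$, so repeating it and taking the heaviest remaining cycle proves the lemma.

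First discard the cycles of measure less than $W/(4m)$. Then repeat the following step while the number $p$ of cycles exceeds $m/g_1$.

By Lemma \ref{lem:link}(b) we get $\Lambda p/40$ disjoint paths between anchors of different cycles. Say that a path is \emph{owned} by the cycle on which it starts. Each path contains a \emph{link}: a subpath from its owner to another cycle, with no inner vertex on any cycle. A cycle owns at most $\Lambda$ links. Call a cycle a \emph{hub} if at least $g_2\Lambda$ links end on it. There are at most $p/g_2$ hubs. If their measure is at least $W/g_1^3$, we output them, with $g=g_2$.

Otherwise remove the hubs from the family and drop the links they own. On each hub, join the remaining links in consecutive pairs along disjoint arcs. Together with the other links, this gives at least $\Lambda p/100$ disjoint \emph{connections} with both ends on cycles of the family. Each inherits an owner from one of its links, and each cycle is incident with at most $2g_2\Lambda$ of them. Put $b=\Lambda/(600g_3)$. A connection is a \emph{loop} if its ends are on the same cycle. Otherwise it is \emph{thick} if its two cycles are joined by at least $b$ connections, and \emph{thin} if not. One of the three kinds has at least $\Lambda p/300$ members.

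In the first two cases below, a new cycle passes through at least four old ones, and can use either of two arcs in each. In the two lightest old cycles we use an arc with at least $\Lambda/2$ anchors, and in the others the arc of larger measure. The new cycle then has $\Lambda$ anchors and a quarter of their measure.

\emph{Loops.} At least $p/300$ cycles own a loop. Using one loop for each, splice these cycles into the hubs in place of the corresponding arcs. Keep the hubs that receive at least four cycles. We get at most $m/g_2$ cycles, of total measure at least
$$\Big(\frac p{300}-\frac{3p}{g_2}\Big)\frac W{16m}\ge\frac W{g_1^3}.$$
We output them, with $g=g_2$.

\emph{Thin connections.} They define a simple graph whose nodes are the cycles. While it has a subgraph of minimum degree at least $g_3$, find a cycle of length more than $g_3$ in that subgraph and delete its nodes. At the end at most $g_3p$ edges remain, and they account for at most $\Lambda p/600$ connections. So at least $p/(1200g_2)$ nodes were deleted. The deleted cycles yield at most $m/g_3$ disjoint cycles of $\Gamma$, of total measure at least $W/g_2^2$. We output them, with $g=g_3$.

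\emph{Thick connections.} They define a simple graph with at least $p/300$ non-isolated nodes and degree at most $s=1200g_2g_3$. Cover these nodes by disjoint stars, with at least $p/600$ leaves in total. Keep $b$ connections for each leaf. In each star, merge the leaves into the center one at a time by Lemma \ref{lem:ladder}, with $k=\lfloor\sqrt{b/2}\rfloor-1$. Each time choose a way that loses at most a $4/k$ fraction of the measure, of the anchors, and of the ends of the kept connections of the star. Now $s$ does not depend on $\Lambda$, while $k$ grows with $\Lambda$. So for large $\Lambda$ every leaf still has $b/2$ connections when its turn comes, and at most a $g_1^{-3}$ fraction of the measure and of the anchors is lost. The family stays anchored, its cycles still have measure at least $W/(4m)$, and we go on to the next step.

The last case lowers $p$ by a factor $1-1/600$, and loses measure at most $2W/g_1^3$, including the hubs. If no other output occurs, then after $O(\log g_1)$ steps we have at most $m/g_1$ cycles of total measure at least $W/2$. We output them, with $g=g_1$.
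\end{proof}

\subsection{Passing through the special edges}

\begin{lemma}\label{lem:attach}
There is a constant $h=h(q)$ such that the following holds for a marked system with a measure, provided $H\ge h$. Given a solution $Q$ with at least $h$ marks, and $h$ disjoint cycles in $\Gamma$ of measure at least $x\ge h$ each, we can find a solution of measure at least $x/2^{q+1}$.
\end{lemma}
\begin{proof}
Take constants $q\ll a\ll h$. Call a subgraph \emph{rich} if it contains an anchor set of size $a$. A subgraph is rich if it contains $a$ marks, or has measure at least $a$, or meets $a$ of the given cycles. In the last case the tails run along these cycles to distinct paths of the system.

\emph{It suffices to find at most $q+1$ disjoint rich cycles whose union contains $S$ and has measure at least $x/2$.} Indeed, Lemma \ref{lem:link}(c) gives $a/20$ disjoint paths between two of them. So one cycle is joined to a single other cycle by $a/(20q)$ disjoint paths with no inner vertex on any of the cycles. By Lemma \ref{lem:ladder} we merge these two, keeping all special edges, half of their measure, and half of the anchors of the first. We repeat at most $q$ times, halving $a$ each time.

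Extend each special edge along $Q$ until the number of marks on it, plus the number of given cycles it meets, reaches $2a$. The union of these subpaths is not all of $Q$. Its components are rich paths, which we call \emph{special}. Discard the at most $q(2a+2)$ given cycles that they meet.

The rest of $Q$ consists of at most $q$ \emph{connecting paths}, which pair up the ends of the special paths. Suppose two connecting paths are joined by arcs of two different given cycles, and these arcs have no inner vertex on any connecting path. Add the two arcs, and delete the parts of the two paths between them. We obtain a new system of connecting paths, possibly with a different pairing, that has fewer edges outside the given cycles. Repeat as long as possible. At the end, at most $q^2$ given cycles meet two or more connecting paths. Let $Q'$ be the union of the special and connecting paths. It consists of at most $q$ disjoint rich cycles.

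If a given cycle avoids $Q'$, add it to $Q'$. If a given cycle meets just one connecting path, in at least two vertices, reroute this path between its first and last common vertex along the arc of larger measure. In both cases we are done.

Otherwise there are $r=40(q+1)$ given cycles $C_1,\ldots,C_r$, each meeting $Q'$ in a single vertex $v_i$, with all $v_i$ on the same connecting path. Take an anchor set with $40$ vertices on each $C_i$. Lemma \ref{lem:link}(c) gives $2r$ disjoint paths from it to a special path. At least $r$ of them avoid all $v_i$, and they start on at least $q+1$ different cycles. So for $q+1$ indices $i$ we get disjoint paths from $C_i-v_i$ to $Q'$ or to another $C_j$, with no inner vertex in $Q'\cup C_1\cup\cdots\cup C_r$.

If one of them ends on $C_j$, reroute the connecting path between $v_i$ and $v_j$ through $C_i$, this path and $C_j$. Otherwise extend each along $C_i$ to a $Q'$-ear from $v_i$ to some vertex $u_i$. In both cases use the arc of $C_i$ of measure at least $x/2$. If some $u_i$ is in the same component of $Q'-S$ as $v_i$, substitute its ear for the subpath between them. If not, two vertices $u_i,u_j$ are in the same component of $Q'-S$. Delete the subpaths $v_i\cdots v_j$ and $u_i\cdots u_j$, and add the two ears. Every new cycle contains one of the ears and is therefore rich. In each case we have the cycles we need.
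\end{proof}

We now present the main result of this section.

\begin{lemma}\label{lem:glue}
Let $m$ be sufficiently large. Given a marked $m$-system whose paths have weight at least $\tau>0$, and a solution with at least $h$ marks, we can find a defect or a solution of weight at least $m^{1-2\alpha}\tau$.
\end{lemma}
\begin{proof}
Let $\mu=w/w(R_i)$ on $R_i$, so that $w\ge\tau\mu$. Lemmas \ref{lem:anchor} and \ref{lem:merge} give a cycle of measure $x=\Omega(m^{1-\alpha}/\log m)$. Let $m'$ be a large constant. Every edge has measure at most $1$, so we can cut the cycle into $3m'$ disjoint arcs of measure at least $x/(6m')$. Group them in consecutive triples. The middle arcs form an $m'$-system. Their supports are the outer arcs, extended by one edge, with anchors taken on distinct paths $R_i$. Apply Lemma \ref{lem:close} to this system, with $\mu$ rescaled on each middle arc. We get $h$ disjoint cycles of $\mu$-measure $\Omega(x)$. Now apply Lemma \ref{lem:attach}.
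\end{proof}

\section{Finding the Paths}\label{sec:find}

We keep the setting of Section \ref{sec:glue}, and let $t$ be the number of terminals. We further assume that $\Gamma$ is a component of $G-Z_0$, where $Z_0$ contains the ends of the special edges and $|Z_0|\le2HK$. The constant $J$ is sufficiently large in terms of $\eps,q,H$ and $K$.

We may make \emph{recursive calls} on instances with at most $x$ terminals, where $1\le x<t$. We assume that they achieve the ratio $x^\eps$ if there is one special edge, and the ratio $\rho(x)=c\,x^\eps$ if the set of special edges is $S$. Here $c\ge1$, and $J$ does not depend on $c$.

\begin{lemma}\label{lem:level}
Let $J\le j\le\log_2t$ and $|Z|\le32Hj^22^j$. Let $T$ be a set of terminals in $\Gamma$, with at most $t/2^j$ in each $Z$-bridge of $\Gamma$. Using $2^{O(j)}$ calls with at most $t/2^j$ terminals each, we can find either a defect, or a set $T'\subseteq T$ with $|T'|\le t/j^2$ and a solution of weight at least
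$$2^{\eps j/2}\,w(P\cap(T\setminus T'))/\rho(t)$$
for every solution $P$.
\end{lemma}
\begin{proof}
Set the weights outside $T$ to zero. Group the $Z$-bridges of $\Gamma$ into $O(2^j)$ edge sets, called \emph{pieces}, with at most $t/2^j$ terminals each. Put $D=j^5$.

\emph{The frame.}
Start with the graph $\Phi$ that has vertex set $Z$ and no edges. While at least $4KH$ components of $\Phi$ have fewer than $1000$ marks, choose one mark in each, apply Lemma \ref{lem:link}(b) to these singletons, and add the paths to $\Phi$. Each round lowers the number of such components by a constant factor, so $\Phi$ has degree $O(j)$. Finally delete the components that still have fewer than $1000$ marks. They contain at most $D/2$ marks.

A vertex $v$ is \emph{good} for a piece $X$ if it lies in a component of $\Phi-X$ with at least $1000$ marks. Here only the edges of $X$ are deleted. A \emph{witness} for this is a minimal subtree of $\Phi-X$ that contains $v$ and $1000$ marks. Such a minimal tree uses at most $1000$ pieces. Taking one in $\Phi$ itself shows that
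\begin{equation}\label{eq:good}
\text{each vertex of $\Phi$ is good for all but at most $1000$ pieces.}
\end{equation}
The graph $\Phi$ will grow, but it gains no new components. So \eqref{eq:good} stays true, and good vertices stay good.

\emph{The greedy choice.}
A \emph{route} for $X$ is a path in $\Gamma$ whose ends are good for $X$ and whose inner vertices are not. We allow the two ends to coincide if they are not marks. The \emph{value} of the route is the weight of its edges in $X$. We choose routes one by one and add them to $\Phi$. A route is \emph{available} if neither of its ends is an end of a chosen route. A piece is \emph{saturated} if $D$ routes have been chosen for it, or if initially more than $D$ marks were not good for it.

For a piece $X$, we approximate the best available route as follows. For each of the two ends, guess the mark at which it lies, or guess that it is not a mark. Represent this end by a new vertex that has copies of the edges at all permitted positions. Delete the good vertices, join the two new vertices by a special edge, keep only the weights in $X$, and make a recursive call. Good vertices that are not marks have no edge in $X$, so no terminal is duplicated.

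In each round we do this for all unsaturated pieces, and choose the route of largest value that was found. We stop after $|Z|$ rounds, or when no route of positive value is found. Let $T'$ consist of the terminals in the pieces that are saturated at the end. By \eqref{eq:good} there are at most $2001|Z|/D$ such pieces, so $|T'|\le t/j^2$.

A vertex lies on one route that brings it into $\Phi$, on at most one route as an end, and by \eqref{eq:good} on at most $1000D$ other routes. So $\Phi$ has degree $O(D)$.

\emph{From routes to a system.}
We claim that any $i$ chosen routes of value at least $\tau$ yield a marked $m$-system with $m=\Omega(i/D^3)$ whose paths have weight at least $\tau/(D+1)$.

A route for $X$ has at most $D$ inner marks. So it has a subpath $R\subseteq X$ between two consecutive marks with weight at least $\tau/(D+1)$. The route and the witnesses for its two ends use $O(D)$ pieces. Say that two routes \emph{conflict} if one of them, or one of its witnesses, uses the piece of the other, or if their paths $R$ share an end. There are $O(iD^2)$ conflicts, so we can find $\Omega(i/D^2)$ routes without conflicts.

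Take the union of these routes and their witnesses, and delete the edges and inner vertices of their paths $R$. Every end of a path $R$ lies in a component with at least $1000$ marks. In a spanning tree of such a component, partition the marks into groups of size between $1000$ and $3000$ that are spanned by edge-disjoint subtrees. (Repeatedly split off branches at a lowest vertex with $1000$ ungrouped marks below it, and add the remainder to the last group.) The support of an end is the subtree of its group.

Each vertex lies in $O(D)$ supports. If two subtrees of a rooted tree meet, one contains the top vertex of the other. So on average a support meets $O(D)$ others. Losing another factor $O(D)$, we make the supports of different paths disjoint. This proves the claim.

\emph{The output.}
By Theorem \ref{thm:RS} we look for a solution with at least $h$ marks. If there is one, then for every $i$ we apply the claim to the first $i$ routes, and apply Lemma \ref{lem:glue} if the system is large enough. In addition, for each piece we make a call on $(G,S)$ with only the weights of that piece. Unless a defect appears, we output the best solution found.

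Fix a solution $P$ and put $W=w(P\cap(T\setminus T'))$. We may assume $W>0$. The graph $P\cap\Gamma$ consists of at most $|Z_0|$ paths. Cutting them at the marks gives at most $|Z|+|Z_0|\le4^j$ segments, each inside one piece. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the weights of the segments in pieces that never become saturated. For some $k$ we have $k\sigma_k\ge W/(3j)$.

If $k\le2^{\alpha j}$, the call on a single piece gives weight at least $W/(3j2^{\alpha j}\rho(t/2^j))$.

Suppose $k>2^{\alpha j}$. Then $P$ has at least $k-|Z_0|\ge h$ marks. Extend each of the $k$ heaviest segments along $P$, in both directions, until it reaches vertices that are good for its piece. We get an available route unless the extension stops at an end of a chosen route or at an end of a path of $P\cap\Gamma$. An extension has at most $D$ inner marks, so each such end stops at most $3D$ of them. Hence during the first $k/(20D)$ rounds some route of value at least $\sigma_k$ is available, and the chosen route has value at least $\sigma_k/\rho(t/2^j)$. The claim gives an $m$-system with $\Omega(k/D^4)\le m\le4^j$. By Lemma \ref{lem:glue} we get weight at least
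$$\frac{m^{1-2\alpha}\sigma_k}{(D+1)\rho(t/2^j)}\ge\frac{W}{\poly(j)\,2^{4\alpha j}\,\rho(t/2^j)}.$$

In both cases the lemma follows, since $\rho(t/2^j)=2^{-\eps j}\rho(t)$, $4\alpha<\eps/2$ and $j\ge J$.
\end{proof}

We now show how to use the defects. Given a set $T$ of terminals, a \emph{coarse cut} is a set $Y\subseteq V(\Gamma)$ together with $r\ge1$ small components of $\Gamma-Y$, each incident with more than $t/2^J$ terminals of $T$, such that $|Y|\le8Hr$. Note that $r<2^J$, so we can find a coarse cut by exhaustive search if one exists.

\begin{lemma}\label{lem:levels}
Let $t\ge2^J$ and let $T$ be a set of terminals in $\Gamma$ that has no coarse cut. Put $\eta=\sum_{j\ge J}2^{-\eps j/2}$. We can find a set $T'\subseteq T$ with $|T'|\le2t/J$ and a solution of weight at least
$$w(P\cap(T\setminus T'))/(\eta\rho(t))$$
for every solution $P$. For each $J\le j\le\log_2t$ we make $2^{O(j)}$ calls with at most $t/2^j$ terminals.
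\end{lemma}
\begin{proof}
Each terminal of $T$ has a \emph{level} between $J$ and $\lfloor\log_2t\rfloor$, and each level $j$ has a set $Z_j$ of marks. We maintain that $|Z_j|\le32Hj^22^j$ and that each $Z_j$-bridge of $\Gamma$ has at most $t/2^j$ terminals of level $j$. Initially all terminals have the largest level, the marks of this level are their ends, and the other sets $Z_j$ are empty.

We process the levels in decreasing order. At level $j$ we apply Lemma \ref{lem:level} to $Z_j$ and the terminals of level $j$. If it succeeds, we record its output, remove these terminals from $T$, and pass to level $j-1$. If it returns a defect $(Y,M)$, we make one of two changes and apply it again. Call a component of $\Gamma-Y$ \emph{heavy} if it meets $M$ and is incident with more than $t/2^j$ terminals of level $j$.

Suppose the heavy components contain less than a quarter of $M$. Remove the other vertices of $M$ from $Z_j$, and then add $Y$. This decreases $|Z_j|$, as $\frac34|M|>|Y|$. A new bridge is either part of an old one, or consists of edges incident with one component that meets $M$ and is not heavy. So the invariant holds.

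Otherwise there are $r\ge|M|/(4H)$ heavy components, and $|Y|\le4Hr$. For each heavy component $B$, let $i(B)$ be the least $i\ge0$ such that $B$ is incident with more than $t/2^{i+1}$ terminals of level greater than $i$. Then $i(B)<j$, and $B$ is incident with at most $t/2^{i(B)}$ terminals of level at least $i(B)$. Fewer than $r/2$ heavy components have $i(B)<J$, since otherwise they would form a coarse cut with $Y$. So for some $i\ge J$, at least $r/(4i^2)$ of them have $i(B)=i$. Add $Y$ to $Z_i$. Give level $i$ to all terminals of higher level that are incident with these components.

The bound on bridges holds by the choice of $i(B)$. We added at most $16Hi^2$ marks for each of these components. Each component brings more than $t/2^{i+1}$ terminals to level $i$, and a terminal enters a level at most once. So $|Z_i|\le32Hi^22^i$ at all times.

Each change decreases $|Z_j|$ or removes more than $t/2^j$ terminals from level $j$. Hence there are $2^{O(j)}$ changes at level $j$. Let $T'$ be the union of the recorded sets, and output the best recorded solution. The bounds follow by summing those of Lemma \ref{lem:level} over $j$.
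\end{proof}

\section{Regions That Are Visited Few Times}\label{sec:regions}

A \emph{region} is a set of edges that are not special. Its \emph{boundary} consists of the vertices that are incident both with an edge in it and with an edge outside it. A \emph{run} of a solution $P$ in a region $E$ is a maximal nontrivial subpath of $P$ with all edges in $E$. A \emph{gap} is a maximal nontrivial subpath with no edge in $E$.

\begin{lemma}\label{lem:replace}
Let $Y^*$ be a set of bounded size that contains the ends of the special edges. Let $E_1,\ldots,E_r$ be a bounded number of edge-disjoint regions with boundaries in $Y^*$, each with at most $x$ terminals. Let $P$ be an unknown solution.
\begin{enumerate}
\item[(a)] Suppose $P$ has at most $s$ runs in each region. With $O(1)$ calls to a $\rho'$-approximation for instances with at most $s$ special edges and at most $x$ terminals, we can find a solution of weight at least $\sum_iw(P\cap E_i)/\rho'$.
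\item[(b)] Suppose $r=1$ and $S$ is contained in at most two gaps of $P$. Then the same conclusion holds with calls that have at most two special edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Guess the cyclic sequence of the vertices of $Y^*$ on $P$. For each subpath between consecutive ones, guess the special edge it consists of, or the region that contains it, or that it avoids all regions. By Theorem \ref{thm:RS} we find a solution $Q$ with the same description.

(a) Process the regions in turn. For $E_i$, take the graph formed by $E_i$, delete the inner vertices of the gaps of $Q$, and add a special edge between the ends of each gap. The runs of $P$ in $E_i$ have the same ends as those of $Q$, and use the same vertices of $Y^*$. So they form a solution together with the new special edges. Make a call on this instance, and replace the runs of $Q$ in $E_i$ by the result. This does not change $Q$ in the other regions.

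(b) Take the graph formed by $E_1$ and $Q$, keep only the weights in $E_1$, and replace only the gaps that meet $S$ by special edges. The runs of $P$ again extend to a solution, and every solution lifts to a solution in $G$.
\end{proof}

A \emph{visit} of a cycle $P$ to a subgraph $B$ is a maximal subpath of $P$ with all its vertices in $B$.

\begin{lemma}\label{lem:thin}
For all $q,s$ there is $N=N(q,s)$ with the following property. Let $P$ be a solution, where $|S|\le q$. Let $B_1,\ldots,B_N$ be disjoint connected subgraphs that contain no end of a special edge. Suppose $P$ visits each at most $s$ times, and one visit to each is designated. Then for some $i$ there is a solution $P'$ such that
\begin{itemize}
\item $P'$ contains the designated visit to $B_i$, and all its edges at $B_i$ are edges of $P$;
\item $S$ is contained in at most two components of $P'-V(B_i)$.
\end{itemize}
\end{lemma}
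\begin{proof}
Number the visits to each subgraph along $P$, starting at a special edge. By Ramsey's theorem we may pass to a large subfamily that is homogeneous in the following sense. All subgraphs have the same number of visits, and the designated visits have the same number. For each $a$, the $a$-th visits lie in one component of $P-S$. The relative order of the visits to $B_i$ and $B_j$ is the same for all $i<j$.

The $a$-th visits then occur in increasing or in decreasing order of $i$. For $a<a'$, either all $a$-th visits precede all $a'$-th visits, or the $a'$-th visit to each subgraph comes before the next $a$-th visit. Hence the visits lie on $k\le s$ disjoint subpaths of $P-S$, called \emph{tracks}, each of which deals with $B_1,B_2,\ldots$ one after another when suitably oriented.

On each track, the \emph{stretch} of $B_i$ is the part from its first to its last visit to $B_i$. As $B_i$ is connected, it contains $P$-ears between stretches that form a spanning tree on the set of tracks. Call them \emph{rungs}. Passing to a subfamily again, we have $6k+3$ subgraphs with the same tree. Let $B$ be the middle one.

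Delete the stretch of $B$ from every track, except for the track of the designated visit and, if $k$ is even, one other track. On each side of $B$, an even number of tracks is now \emph{loose}, meaning that it ends in a vertex of degree one. We repair each side separately. Every operation uses rungs of new subgraphs, further from $B$ than those used before, so all tracks are intact beyond the last operation.

First we remove the loose ends. Root the tree, and process its vertices other than the root, children before parents. If the current track $a$ is loose, take a rung to its parent $b$. Add the rung and delete the dangling part of $a$. If $b$ is loose, delete its dangling part too. If not, delete the edge of $b$ next to the rung on the side away from $B$, so that $b$ becomes loose. In both cases $a$ is no longer loose, and the number of loose tracks stays even. So at the end the root is not loose either. After doing this on both sides, we have disjoint cycles that contain $S$ and the designated visit.

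Next we reconnect. For each edge $ab$ of the tree, if the intact outer parts of $a$ and $b$ lie on different cycles, merge these cycles. To do so, add two rungs between $a$ and $b$ and delete the parts of the tracks between the rungs. After this, the outer parts of all tracks on one side of $B$ lie on a single cycle. The same holds on the other side. The designated visit leads to both sides, so these two cycles coincide. This cycle $P'$ contains all of $P$ outside the tracks, and hence $S$. It meets $B$ only within at most two stretches, and these contain no special edge.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:alg}

We give two algorithms that call each other. Algorithm 1 handles instances with at most $q_1=2$ special edges and has ratio $\rho_1(t)=t^\eps$. Algorithm 2 handles at most $q_2$ special edges and has ratio $\rho_2(t)=c\,t^\eps$. The constants $q_2$ and $c$ are chosen below.

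Algorithm 1 implies the theorem. For a path between two vertices, add a special edge between them. For an arbitrary path, try all pairs. For a cycle, try each edge as the special edge, and count its weight separately.

The two algorithms differ only in their constants and in Step 3. We put $\theta=10^{-1/\eps}$ and $s=\lceil12H/\theta\rceil$. If $t$ is at most a constant $t_0$, we solve the instance exactly by Theorem \ref{thm:RS}. Otherwise let $P$ be an optimal solution. We make a bounded number of guesses about $P$, each with a bounded number of options. We try all of them and output the best solution found. We prove the ratios by induction on $t$, following the correct guesses.

\paragraph{Step 1: cells.}
Call a vertex set \emph{large} if it is incident with more than $t/K$ terminals. Start with the set $Z_0$ of ends of special edges. The components of $G-Z_0$ are called \emph{cells}. While some cell $\Gamma$ has a set $Y$ of at most $H$ vertices such that $\Gamma-Y$ has two large components, add $Y$ to $Z_0$. Each time the number of large cells increases, and it is always less than $K$. So at the end $|Z_0|\le2q+HK\le2HK$, and every cell satisfies (U).

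\paragraph{Step 2: regions.}
Group the edges incident with small cells, cell by cell, into at most $2K+1$ regions with at most $t/K$ terminals each. A terminal is \emph{covered} if it lies in a region. While some large cell has a coarse cut $Y$ for its uncovered terminals, do the following. The cycle $P$ has at most $2|Y|\le16Hr$ edges at $Y$. Guess one of the $r$ components that is joined to $Y$ by at most $16H$ edges of $P$, and make the set of edges incident with it a region. This happens fewer than $2^J$ times. Let $Y^*$ be the union of $Z_0$ and all these sets $Y$. It contains the boundaries of all regions, and
$$|Y^*|\le y:=2HK+8H4^J.$$

For an edge set $E$, let $f(E)$ be the number of vertices outside $Z_0$ at which $P$ has exactly one edge in $E$. Every region has $f(E)\le16H$. Since $f$ is a cut function,
$$f(E\setminus E')+f(E'\setminus E)\le f(E)+f(E').$$
So if two regions overlap, we can remove the common part from one of them without increasing its value of $f$. Guessing the right choices, we make the regions edge-disjoint. Their union does not change and their boundaries stay in $Y^*$.

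Call a region \emph{wild} if $P$ has edges in it at more than $8H/\theta$ vertices of $Z_0$, and \emph{tame} otherwise. Guess which regions are wild. There are at most $\theta K/2$ of them, so they contain at most $\theta t/2$ terminals. We ignore guesses that violate this bound. In a tame region $P$ has at most $s$ runs.

\paragraph{Step 3: tame regions.}
Let $W$ be the weight of the edges of $P$ that lie in tame regions and have no end in $Y^*$. We find a solution of weight at least $5W/\rho(t)$, where $\rho$ is the ratio of the current algorithm.

Algorithm 1 uses Lemma \ref{lem:replace}(a) with calls to Algorithm 2. It obtains weight at least $W/\rho_2(t/K)$. This suffices if, for the constants of Algorithm 1,
\begin{equation}\label{eq:one}
s\le q_2\qquad\text{and}\qquad K^\eps\ge10c.
\end{equation}

Algorithm 2 does two things. For each region it calls itself on $(G,S)$, with only the weights of that region. Also, for each region $E$, each $Y\subseteq Y^*$, and each $Y$-bridge of the graph $E$ that contains a terminal, it applies Lemma \ref{lem:replace}(b) to this bridge, with calls to Algorithm 1.

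For the analysis, take for each tame region $E$ the set $Y$ of vertices of $Y^*$ that are not inner vertices of runs of $P$ in $E$. Consider the components of the graph $E$ minus $Y$ that meet $P$. Over all tame regions there are at most $y$ of them. They are disjoint and connected, and they contain no end of a special edge. Their visits are the interiors of runs, so each is visited at most $s$ times. Let $W_1\ge W_2\ge\cdots$ be the weights of $P$ in these components, padded with zeros. They sum to at least $W$. With $N=N(q_2,s)$ we have
$$W\le NW_1+yW_N.$$
The calls of the first kind give weight at least $W_1/\rho_2(t/K)$. If $W_N>0$, apply Lemma \ref{lem:thin} to the first $N$ components, designating the heaviest visits. The resulting solution $P'$ satisfies the condition of Lemma \ref{lem:replace}(b) for one of the bridges. So the calls of the second kind give weight at least $W_N/(s\rho_1(t))$. The best solution found has weight at least $W/(N\rho_2(t/K)+ys\rho_1(t))$. This suffices if, for the constants of Algorithm 2,
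\begin{equation}\label{eq:two}
K^\eps\ge10N\qquad\text{and}\qquad c\ge10ys.
\end{equation}

\paragraph{Step 4: the other terminals.}
In each large cell, apply Lemma \ref{lem:levels} to the uncovered terminals with both ends in the cell. Let $T^*$ consist of the resulting sets $T'$ and of the terminals in wild regions. We take $J$ so large that $2K/J\le\theta/2$ and $K\eta\le1/10$. Then $|T^*|\le\theta t$. The algorithm calls itself on $(G,S)$ with only the weights of $T^*$. Finally, for each terminal it finds a solution through that terminal, if there is one.

\paragraph{The ratio.}
Let $A$ be the weight of the output. Every terminal of $P$ belongs to at least one of the following classes.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Terminals of $P$ & Bound on their weight\\
\hline
with an end in $Y^*$ & $2y\cdot A$\\
in tame regions, with no end in $Y^*$ & $\rho(t)A/5$\\
uncovered, inside a large cell, not in $T^*$ & $K\eta\,\rho(t)A\le\rho(t)A/10$\\
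in $T^*$ & $\rho(\theta t)A=\rho(t)A/10$\\
\hline
\end{tabular}
\end{center}

If $t_0^\eps\ge20y$, the sum is at most $\rho(t)A$. This completes the induction.

\paragraph{The constants.}
Recall that $H$, and hence $s$, depends only on $\eps$ and the bound on the number of special edges. So the constants can be chosen in the following order.
\begin{enumerate}
\item Choose $H$ and $s$ for Algorithm 1, and put $q_2=s$.
\item Choose $H,s,N,K,J$ for Algorithm 2, in this order, and then $c$, so that \eqref{eq:two} holds.
\item Choose $K$ for Algorithm 1 so that \eqref{eq:one} holds, and then $J$.
\item Choose $t_0$ sufficiently large for both algorithms.
\end{enumerate}

\paragraph{The running time.}
Among parallel edges that are not special we keep only the heaviest. A call adds at most two vertices, and the depth of the recursion is $O(\log t)$. So all instances have polynomial size, and each call takes polynomial time apart from its own recursive calls. A call with $t$ terminals makes
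\begin{itemize}
\item $O(1)$ calls with at most $t/2$ terminals;
\item calls on bridges, each with between $1$ and $t/2$ terminals, and with $O(t)$ terminals in total;
\item $2^{O(j)}$ calls with at most $t/2^j$ terminals, for each $J\le j\le\log_2t$.
\end{itemize}
Give a call with $x$ terminals the potential $\max(x,1)^d$. For a sufficiently large constant $d$, the calls made directly by a given call have at most half of its potential in total. So there are $O(t^d)$ calls, and the running time is polynomial. \qed

\end{document}
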